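# Absolutely continuous spectrum at every frequency and every phase is stable under analytic long-range perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila proved that the almost Mathieu operator has purely absolutely continuous spectrum, for every irrational frequency and every phase, exactly when $|\lambda|<1$. We prove that for $|\lambda|\ne1$ this dichotomy survives all small analytic self-adjoint perturbations, including infinite-range, phase-dependent hopping. The permitted size of the perturbation depends only on $\lambda$. We also prove stable absolute continuity, at every frequency and phase, on the subcritical spectrum of any analytic potential. The main step is that this spectrum has positive upper density at each of its points.

## 1. Results

Throughout, $\alpha$ is irrational, $\mathbb T=\mathbb R/\mathbb Z$, and $\|t\|=\operatorname{dist}(t,\mathbb Z)$ for real $t$. For a $1$-periodic function $f$, let $\|f\|_h=\sup_{|\operatorname{Im}x|<h}|f(x)|$ and $\|f\|_0=\sup_{\mathbb R}|f|$.

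Let $\mathcal A_{h,\kappa}$ consist of the series $W=\sum_{k\in\mathbb Z}w_kS^k$, with $w_k$ periodic and holomorphic in $|\operatorname{Im}x|<h$, such that
$$\|W\|_{h,\kappa}=\sum_k e^{\kappa|k|}\|w_k\|_h<\infty .$$
The rules $Sw=w(\cdot+\alpha)S$, $S^*=S^{-1}$ and $w^*(x)=\overline{w(\bar x)}$ make this a Banach $*$-algebra. For each phase $\theta$ it acts on $\ell^2(\mathbb Z)$ by
$$(W_\theta u)_n=\sum_k w_k(\theta+n\alpha)u_{n+k}.$$
For real analytic $v$, put $H_v=S+S^{-1}+v$. The almost Mathieu operator is the case $v=2\lambda\cos2\pi x$.

**Theorem A.** *Let $v=2\lambda\cos 2\pi x$ with $|\lambda|\neq1$. There are $h,\kappa,\varepsilon>0$, depending only on $\lambda$, with the following property. For every irrational $\alpha$, every $W=W^*$ with $\|W\|_{h,\kappa}<\varepsilon$, and every $\theta$, the spectrum of $(H_v+W)_\theta$ is*

- *purely absolutely continuous if $|\lambda|<1$;*
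- *purely singular if $|\lambda|>1$.*

*For $|\lambda|<1$ one can take $e^{2\pi h}=e^{\kappa}=6/(1-|\lambda|)$.*

If $\varepsilon$ may depend on $\alpha$, we can allow any $h,\kappa$ and any analytic potential. Subcritical energies are defined in Section 2.

**Theorem B.** *Let $\alpha$ be irrational, $h,\kappa>0$, and let $v$ be real analytic with $\|v\|_h<\infty$. Let $I\subset\mathbb R$ be compact, and suppose every energy in $I\cap\sigma(H_v)$ is subcritical. There is $\varepsilon>0$ such that, for every $W=W^*$ with $\|W\|_{h,\kappa}<\varepsilon$ and every $\theta$:*

1. *All spectral measures of $(H_v+W)_\theta$ are absolutely continuous on $I$.*
2. *At every point $E\in I$ of the spectrum $\sigma$ of this operator,*
$$\limsup_{r\to0}\frac{|\sigma\cap(E-r,E+r)|}{2r}\ge c_*,$$
*where $c_*>0$ is an absolute constant.*

### Previous results and what is new

Theorem A with $W=0$ is Avila's theorem [A1], which followed [J], [AJ] and [AD]. At $|\lambda|=1$ the unperturbed spectrum is singular, but this is clearly not stable.

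For general potentials, [A1] treats small $v$ when the continued fraction denominators satisfy $\log q_{n+1}=o(q_n)$. Avila's almost reducibility theorem [A2, A4] carries such results to subcritical energies. He announced absolute continuity in the subcritical regime for arbitrary frequencies, deferring the spectral analysis to a sequel of [A2]. That sequel was still cited as in preparation in October 2026 (arXiv:2610.18259). The statement of Theorem B(1) for $W=0$ is therefore his. The proof below does not use the almost reducibility theorem.

For long-range perturbations, the best all-phase result I know is due to Wang, Xu and Zhou [WXZ]. It covers *finite-range* perturbations of the subcritical almost Mathieu operator at *Diophantine* frequencies. Li, Wang, You and Zhou [LWYZ] construct a finite-dimensional cocycle for analytic hopping and small potential. Their main spectral applications also assume a Diophantine frequency.

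The new points are these:

- Stability holds for **every** irrational frequency and every phase.
- The perturbation may have **infinite range** and phase-dependent hopping.
- In Theorem A the threshold is **independent of the frequency**.
- Theorem B(2) is, to my knowledge, new at Liouville frequencies even for $W=0$. It cannot be strengthened to Carleson homogeneity, which fails for some almost Mathieu operators at every nonzero coupling [ALSZ].

### Method

Section 3 reduces the operator exactly to an energy-dependent Jacobi matrix, by a noncommutative form of Weierstrass preparation. Section 4 proves the density statement by one argument for all frequencies. The use of approximate Bloch waves there, with lower bounds by interpolation and the resulting conjugacies, comes from [AJ] and [A1]. We construct these waves directly from subcriticality. Section 5 excludes singular spectrum using a theorem of Poltoratski and Remling.

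## 2. Quoted results

For $A:\mathbb T\to SL(2,\mathbb C)$, write $A^{(k)}(x)=A(x+(k-1)\alpha)\cdots A(x)$ and $A^{(-k)}(x)=A^{(k)}(x-k\alpha)^{-1}$. Let $L(A)$ be the Lyapunov exponent. We abbreviate "uniformly hyperbolic" to UH.

A real analytic cocycle is *subcritical* if $L(A(\cdot+iy))=0$ for all small $|y|$. By unique ergodicity, $\|A^{(k)}\|_h\le e^{o(|k|)}$ then holds for some $h>0$. An energy $E$ is subcritical for $H_v$ if the cocycle $\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}$ is subcritical. Let $R_\varphi$ be the rotation by angle $2\pi\varphi$.

**(F1) Global theory [A3].** For analytic $A$, the function $y\mapsto L(A(\cdot+iy))$ is convex and piecewise affine, with slopes in $2\pi\mathbb Z$. It is even if $A$ is real. Call $A$ *regular* if this function is affine near $0$. Regularity is an open condition, and a regular real cocycle is either subcritical or UH.

**(F2) Rotation number [H, JM].** A real cocycle homotopic to a constant has a rotation number $\rho(A)\in\mathbb T$, continuous in $A$. It is the uniform limit of the mean turning angle of a vector, divided by $2\pi$. For continuous $\varphi:\mathbb T\to\mathbb R$,
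$$\Big\|\rho(A)-\int\varphi\Big\|\le C\|A-R_\varphi\|_0 .$$
If $B:\mathbb T\to PSL(2,\mathbb R)$ has degree $k$, meaning that it is homotopic to $R_{kx/2}$, then
$$2\rho(A)=2\rho\big(B(\cdot+\alpha)^{-1}AB\big)+k\alpha \pmod 1.$$
In particular, $2\rho(A)\in\alpha\mathbb Z+\mathbb Z$ if $A$ is UH.

Put $DC(\gamma)=\{\rho:\|2\rho-k\alpha\|\ge\gamma(1+|k|)^{-2}\text{ for all }k\in\mathbb Z\}$.

**(F3) Local reducibility to rotations** ([AFK, HY], in the form stated in [AYZ, Theorem 2.1]). There are $c_0,N_0>0$ such that the following holds for every irrational $\alpha$ and $0<s,\gamma<1$. Let $A$ be real analytic with $\rho(A)\in DC(\gamma)$. Suppose $\|A-R\|_s\le\epsilon<c_0(\gamma s)^{N_0}$ for a constant rotation $R$. Then there is an analytic $B':\mathbb T\to SL(2,\mathbb R)$ such that
$$B'(x+\alpha)^{-1}A(x)B'(x)=R_{\varphi(x)},\qquad \|B'-\mathrm{Id}\|_0\le\epsilon^{1/2}.$$

**(F4) Poltoratski–Remling [PR, Theorem 1.1(a)].** Suppose the boundary values of a Herglotz function have zero real part almost everywhere on a Borel set $\mathcal D$. Then the singular part of its measure is carried by the points where $\mathcal D$ has density zero.

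## 3. Reduction to a Jacobi matrix

Fix $E_0\in\mathbb R$. Put $J=H_v-E_0$ and $A_\circ=\begin{pmatrix}E_0-v&-1\\1&0\end{pmatrix}$. In this section we assume
$$\|A_\circ^{(k)}\|_h\le C_0e^{\kappa_0|k|}\quad(k\in\mathbb Z),\qquad 0\le\kappa_0<\kappa. \tag{1}$$
Let $H=H_v+W$, where $W=W^*$ and $\|W\|_{h,\kappa}<\varepsilon$. Let $\Omega=\{|z-E_0|<\varepsilon\}$. The required smallness of $\varepsilon$ and the constants $C$ below depend only on $C_0,\kappa_0,\kappa$.

**Lemma 1.** *For $z\in\Omega$ there is a factorization*
$$H-z=T_{\bar z}^*J_zT_z. \tag{2}$$
*Here $T_z,J_z\in\mathcal A_{h,\kappa}$ are holomorphic and $C$-Lipschitz in $z$, and lie within $C\varepsilon$ of $1$ and $J$ respectively. Moreover, $J_z$ is tridiagonal and $J_z^*=J_{\bar z}$.*

*Proof.* For $k\ge2$ put
$$Q_k=\sum_{j=1}^{k-1}\big[A_\circ^{(k-1-j)}(\cdot+(j+1)\alpha)\big]_{11}S^j .$$
Variation of constants expresses $u_k$ in terms of $u_0,u_1$ and $(Ju)_1,\dots,(Ju)_{k-1}$. It shows that $S^k-Q_kJ$ contains only the powers $S^0$ and $S^1$. By (1), $\|Q_k\|_{h,\kappa}\le Ce^{\kappa k}$.

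For $X=\sum x_kS^k$, we therefore have bounded complex-linear maps
$$QX=\sum_{k\ge2}x_kQ_k,\qquad Q'X=(Q(X^*))^*,\qquad \Pi X=X-(QX)J-J(Q'X).$$
The element $\Pi X$ is tridiagonal, and $\Pi(X^*)=(\Pi X)^*$. The polynomial map
$$\Phi(X)=(1+QX)(J+\Pi X)(1+Q'X)-J$$
satisfies $\Phi(X)=X+O(\|X\|^2)$ and $\Phi(X^*)=\Phi(X)^*$. By the inverse function theorem, it has a holomorphic Lipschitz inverse near $0$, which commutes with $*$.

Take $X_z=\Phi^{-1}(W+E_0-z)$, $T_z=1+Q'X_z$ and $J_z=J+\Pi X_z$. ∎

Write $J_z=a_zS+b_z+S^{-1}\tilde a_z$, so that $\tilde a_z=a_{\bar z}^*$. Both $a_z$ and $\tilde a_z$ are close to $1$. Put
$$g_z=(a_z\tilde a_z)^{1/2},\qquad \omega_z=g_z/a_z,\qquad A_z=\begin{pmatrix}-b_z/g_z&-1/g_z\\ g_z&0\end{pmatrix}.$$
In terms of $Y(n)=(u_n,\ \tilde a_z(x+(n-1)\alpha)u_{n-1})$, the equation $(J_z)_xu=0$ becomes
$$Y(n+1)=(\omega_zA_z)(x+n\alpha)Y(n).$$
We identify a solution with $Y=Y(0)\in\mathbb C^2$.

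For real $z$ and $x$, we have $|\omega_z|=1$, and $A_z$ is real and homotopic to a constant. Also $\|A_z-A_\circ\|_h\le C\varepsilon$ and $\|\omega_z-1\|_h\le C\varepsilon$. Expanding products around $A_\circ$ and using (1), we see that all solutions satisfy
$$|Y(n)|\le Ce^{\kappa_1|n-m|}|Y(m)|,\qquad \kappa_1=(\kappa_0+\kappa)/2. \tag{3}$$

Write $[Y]=\operatorname{Im}(Y_1\overline{Y_2})$. This form is preserved by $SL(2,\mathbb R)$.

**Lemma 2.** *For nonreal $z\in\Omega$, the cocycle $A_z$ is UH. Its stable and unstable lines $\mathcal E^s_z(x)$, $\mathcal E^u_z(x)$ consist of the solutions that are square summable at $+\infty$ and $-\infty$, respectively. For $\operatorname{Im}z>0$,*
$$[Y]\le C|Y|^2\operatorname{Im}z\ \text{ on }\mathcal E^s_z,\qquad [Y]\ge-C|Y|^2\operatorname{Im}z\ \text{ on }\mathcal E^u_z. \tag{4}$$

*Proof.* Define $\mathcal E^{s}$ and $\mathcal E^{u}$ by square summability. By (2), $G=(J_z)_x^{-1}$ exists and is bounded uniformly in $x$. By the Combes–Thomas estimate, its entries decay exponentially, uniformly in $x$.

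Let $\chi$ be the indicator of $\{n\ge0\}$. For a solution $u$, the sequence $f=J_z(\chi u)$ vanishes except for
$$f_{-1}=a_z(x-\alpha)Y_1,\qquad f_0=-Y_2 .$$
The solution $\chi u-Gf$ decays at $-\infty$, and its difference from $u$ decays at $+\infty$. Since $J_z$ has no $\ell^2$ kernel, $\mathbb C^2=\mathcal E^s\oplus\mathcal E^u$. The projections are continuous in $x$ and holomorphic in $z$, and the decay is uniformly exponential.

Let $\operatorname{Im}z>0$, and take inner products linear in the second slot. For $\phi\in\ell^2$, (2) gives
$$\operatorname{Im}\langle T_{\bar z}T_z^{-1}\phi,J_z\phi\rangle=-\|T_z^{-1}\phi\|^2\operatorname{Im}z\le0 .$$
Take $\phi=\chi u$ if $u\in\mathcal E^s$, and $\phi=(1-\chi)u$ if $u\in\mathcal E^u$. Then $J_z\phi=\pm f$. Since $\|T_{\bar z}T_z^{-1}-1\|_{h,\kappa}\le C\operatorname{Im}z$, the bound (3) yields
$$\operatorname{Im}\langle\phi,J_z\phi\rangle\le C|Y|^2\operatorname{Im}z .$$
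In the first case $\langle\phi,J_z\phi\rangle=-\overline{Y_1}Y_2$. In the second it equals $-(a_z/a_{\bar z})(x-\alpha)\,Y_1\overline{Y_2}$, and $a_z/a_{\bar z}=1+O(\operatorname{Im}z)$. This proves (4).

Decrease $\varepsilon$ so that $C\varepsilon<1/4$ in (4). Then neither subspace is all of $\mathbb C^2$, so both are lines. The same argument, with signs reversed, works for $\operatorname{Im}z<0$.

The ratio of the growth along the two lines is exponential and is unaffected by the scalar $\omega_z$. Since $\det A_z=1$ and the angle between the lines is bounded below, $A_z$ is UH with this splitting. ∎

Fix $\theta$. Let $P_z$ be the $2\times2$ matrix equal to $+1$ on $\mathcal E^s_z(\theta)$ and $-1$ on $\mathcal E^u_z(\theta)$. By reality of the family, $P_{\bar z}=\overline{P_z}$.

**Lemma 3.** *Let $F(z)=\langle\delta_j,(H_\theta-z)^{-1}\delta_j\rangle$, where $j\in\mathbb Z$. Then*
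$$F(z)=f(z)+\Lambda_z(P_z),\qquad z\in\Omega\setminus\mathbb R, \tag{5}$$
*where the scalar $f(z)$ and the linear functional $\Lambda_z$ are holomorphic on all of $\Omega$.*

*Proof.* Let $u_m^+$ and $u_m^-$ solve $J_zu=\delta_m$ and vanish for $n\le m$ and $n\ge m$, respectively. Their difference solves the homogeneous equation. We have
$$G\delta_m=\tfrac12(u_m^++u_m^-)+\tfrac12P_z(u_m^+-u_m^-),$$
because the right side solves $J_zu=\delta_m$ and decays at both ends.

Replace $P_z$ by an arbitrary fixed matrix. The $n$th entry of each term is then holomorphic on $\Omega$, and is $O(e^{\kappa_1(|n|+|m|)})$ by (3). Insert the formula into $(H-z)^{-1}=T_z^{-1}G(T_{\bar z}^*)^{-1}$. The outer factors have off-diagonal decay at rate $\kappa>\kappa_1$, so the double sums converge uniformly. ∎

## 4. The density theorem

Let $A_z$ be the family just constructed. Write $L(z)=L(A_z)$, and let $\rho(E)$ be a continuous real lift of $\rho(A_E)$. Define
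$$\Sigma=\{E\in\Omega\cap\mathbb R: A_E\text{ is not UH}\},\qquad \mathcal D=\Big\{E\in\Omega\cap\mathbb R:\rho(E)\in\bigcup_{\gamma>0}DC(\gamma)\Big\}.$$
By (F2), $\mathcal D\subset\Sigma$.

**Proposition 4.** *Suppose that $A_E$ is subcritical for every $E\in\Sigma$.*

*(a) If $E\in\mathcal D$, then $A_E$ is conjugate to a cocycle of rotations. For every $x$, the lines $\mathcal E^u_{E+i\eta}(x)$ and $\mathcal E^s_{E+i\eta}(x)$ converge as $\eta\downarrow0$. Their limits are distinct and complex conjugate to each other.*

*(b) The set $\mathcal D$ has upper density at least $c_*$ at every point of $\Sigma$.*

### 4.1. A Thouless formula

The function $L$ is nonnegative, subharmonic and symmetric under $z\mapsto\bar z$. We shall use the coordinates
$$\ell(Y)=Y_1+iY_2,\qquad w(Y)=\frac{Y_1-iY_2}{Y_1+iY_2}.$$
Since $|Y_1\pm iY_2|^2=|Y|^2\pm2[Y]$, the condition $[Y]\geq 0$ describes the disc $|w|\le1$.

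**Lemma 5.** *The function $L$ is harmonic off $\mathbb R$, and its Riesz measure $\nu=\frac1{2\pi}\Delta L$ equals $-2\,d\rho$. In particular, $\rho$ is nonincreasing.*

*Proof.* This is the complex rotation number argument of [JM]. We work near a real point. By (4), the coordinate $w^u_z(x)$ of the unstable line satisfies $|w^u_z|\le1+O(\operatorname{Im}z)$ for $\operatorname{Im}z>0$.

Since $A_E$ is homotopic to a constant, $\ell(A_z(x)Y)/\ell(Y)$ has a continuous logarithm $\Psi(z,x,w)$. It is defined for $x\in\mathbb T$ and $w$ in a neighborhood of the closed unit disc. The function
$$\zeta(z)=\int_{\mathbb T}\Psi(z,x,w_z^u(x))\,dx$$
is holomorphic for $\operatorname{Im}z>0$, and $\operatorname{Re}\zeta=L$.

For real $E$ and $|w|\le1$, the $n$-step Birkhoff sum of $\Psi$ is a branch of $\log(a+bw)$ with $|b|<|a|$. Its imaginary part therefore varies by less than $\pi$ over the disc. On $|w|=1$ it is the turning angle of a real vector, which is $2\pi n\rho(E)+o(n)$.

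By invariance, $n\zeta(z)$ is the integral of the $n$-step sum along the unstable line. Letting $z\to E$ and then $n\to\infty$ gives $\operatorname{Im}\zeta(z)\to2\pi\rho(E)$.

Finally, let $\phi(E+iy)$ be a test function even in $y$. Green's formula and the Cauchy–Riemann equations give
$$\int L\,\Delta\phi=2\lim_{y\downarrow0}\int\phi\,\partial_yL\,dE=4\pi\int\rho\,\partial_E\phi\,dE .$$
By symmetry of $L$, this proves the lemma. ∎

Fix $E_*\in\Sigma$. From now on, constants may depend on $\alpha$, on the family and on $E_*$. Since $L$ is positive and harmonic off $\mathbb R$, Harnack's inequality gives $L(z)\ge c'|\operatorname{Im}z|$ near $E_*$.

Let $m_E(r)$ be the mean of $L$ on the circle $|z-E|=r$. For $E\in\Sigma$ we have $L(E)=0$. Thus, for $E\in\Sigma$ near $E_*$ and small $r$, Jensen's formula gives
$$c_1r\le m_E(r)=\int_0^r\nu([E-t,E+t])\,\frac{dt}t,\qquad c_1>0. \tag{6}$$

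### 4.2. Approximate Bloch waves

Decrease $h$ so that $\|A_{E_*}^{(k)}\|_h\le e^{o(k)}$. By submultiplicativity and continuity, for every $\eta>0$ there is $C_\eta$ such that
$$\|A_z(\cdot+(k-1)\alpha')\cdots A_z(\cdot)\|_h\le C_\eta e^{\eta k}\qquad(k\ge0) \tag{7}$$
for all $(\alpha',z)$ in a neighborhood of $(\alpha,E_*)$. The neighborhood depends on $\eta$, and $\alpha'$ may be rational.

Let $q\to\infty$ through the continued fraction denominators of $\alpha$. We use three standard facts:

- $\|k\alpha\|\ge1/(2q)$ for $0<|k|<q$;
- $\|q\alpha\|\le1/q$;
- any $q$ consecutive points of an orbit come within $2/q$ of every point of $\mathbb T$.

All estimates below are uniform over $E\in\Sigma$ with $|E-E_*|\le1/q$. We write $A=A_E$.

**Lemma 6.** *There is $c>0$ such that the following holds for all large $q$. There are $\xi$ with $|\xi|=1$ and a $\mathbb C^2$-valued trigonometric polynomial $U$ such that*
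$$\|AU-\xi U(\cdot+\alpha)\|_0\le e^{-cq}. \tag{8}$$
*The frequencies of $U$ lie in a set of $q$ consecutive integers, and $|\hat U_j|\le|\hat U_0|=1$ for all $j$.*

*Proof. Step 1: a bounded solution in Fourier space.* On $\ell^\infty(\mathbb Z,\mathbb C^2)$, let $K$ be convolution with $\hat A$, and let $D=\operatorname{diag}(e^{2\pi ij\alpha})$. For $k\in\mathbb Z$, the operator $(D^{-1}K)^k$ is $D^{-k}$ times convolution with the Fourier coefficients of $A^{(k)}$. Since $A$ is subcritical, the spectrum of $D^{-1}K$ lies on the unit circle.

Every point of this spectrum is a boundary point, hence an approximate eigenvalue. Translate unit approximate eigenvectors so that their norms are almost attained at $0$. This only rotates the eigenvalue. A pointwise subsequential limit gives
$$Ku=\xi Du,\qquad |\xi|=1,\qquad |u_j|\le|u_0|=1 .$$

*Step 2: a finite matrix with decaying inverse.* Put $\beta=\pi h$ and $\eta=\beta/32$. On $\mathbb Z/n\mathbb Z$, with cyclic distance $d$, use the submultiplicative norm
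$$\|M\|_\ast=\max_i\sum_j\|M_{ij}\|e^{\beta d(i,j)}$$
on matrices with $2\times2$ blocks. Cyclic convolution with the periodized Fourier coefficients of a function $f$ is multiplicative in $f$, and has norm at most $C\|f\|_h$. Let $K_n$ be this matrix for $f=A$. With $p$ the integer nearest to $n\alpha$, put
$$D_n=\operatorname{diag}(e^{2\pi ij\alpha})_{0\le j<n},\qquad D_n'=\operatorname{diag}(e^{2\pi ijp/n})_{0\le j<n}.$$

For large $n$ and $q$, apply (7) with $\alpha'=p/n$. It gives $\|(D_n'^{-1}K_n)^k\|_*\le Ce^{\eta k}$. A Neumann series then gives $\|(K_n-tD_n')^{-1}\|_*\le C_1$ for $|t|=e^{2\eta}$, with $C_1$ independent of $n$ and $q$.

The return times of an irrational rotation to an interval have bounded gaps. So for large $q$ we can choose
$$q/200\le n\le q/100\qquad\text{with}\qquad 2\pi e^{2\eta}C_1\|n\alpha\|\le1/2 .$$
Since $\|D_n-D_n'\|_*\le2\pi\|n\alpha\|$, we obtain $\|(K_n-tD_n)^{-1}\|_*\le2C_1$ for $|t|=e^{2\eta}$.

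The polynomial $\mathcal P(t)=\det(K_n-tD_n)$ has degree $2n$. Let $\mathcal M>0$ be its maximum modulus on the unit circle. Then $|\mathcal P|\le e^{4\eta n}\mathcal M$ on $|t|=e^{2\eta}$. The adjugate of $K_n-tD_n$ is polynomial in $t$. By the maximum principle, its $(i,j)$ block has norm at most $2C_1e^{4\eta n}\mathcal Me^{-\beta d(i,j)}$ on $|t|=1$.

By Bernstein's inequality, $|\mathcal P|\ge\mathcal M/2$ on an arc $\Gamma$ of the unit circle of half-length $1/(4n)$. Consequently
$$\|(K_n-tD_n)^{-1}_{ij}\|\le4C_1e^{4\eta n}e^{-\beta d(i,j)},\qquad t\in\Gamma. \tag{9}$$

*Step 3: truncation.* Suppose $t=\xi e^{2\pi ik\alpha}\in\Gamma$. Apply $K_n-tD_n$ to $(u_{k+j})_{0\le j<n}$. The result differs from $(K-\xi D)u=0$ only through convolution terms crossing an end of the block. Its $i$th entry is therefore $O(e^{-2\beta d(i,0)})$. By (9),
$$|u_{k+j}|\le Ce^{4\eta n-\beta d(j,0)}.$$
Hence $|u_l|\le Ce^{-\beta n/8}$ whenever $l$ is within $n/4$ of $m=k+\lfloor n/2\rfloor$.

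Since $1/(8\pi n)>3/q$, we can choose $k$ with $-q<m\le0$ such that both $\xi e^{2\pi ik\alpha}$ and $\xi e^{2\pi i(k+q)\alpha}$ lie in $\Gamma$. Let $\hat U$ be the restriction of $u$ to $[m,m+q-1]$. Then
$$\|(K-\xi D)\hat U\|_{\ell^1}\le C\sum_l|u_l|e^{-2\beta\operatorname{dist}(l,\{m,m+q\})}\le Ce^{-\beta n/8}.$$
This proves (8) with $c=\beta/2000$. ∎

**Lemma 7.** *On the real line, $e^{-o(q)}\le|U|\le q$. Moreover, for $z$ near $E_*$,*
$$L(z)\le e^{o(q)}\big(e^{-cq}+|z-E_*|\big)^{1/2}. \tag{10}$$

*Proof.* The Lagrange basis polynomials for the nodes $t_j=e^{2\pi ij\alpha}$, $0\le j<q$, are bounded by $e^{o(q)}$ on the unit circle. To see this, truncate $\log|t-t_j|$ from below at $-M$ and use equidistribution, together with $\int_{\mathbb T}\log|t-e^{2\pi ix}|\,dx=0$. Letting $M\to\infty$ bounds the numerators by $e^{o(q)}$. In a denominator, the $1/(2q)$-separation of the nodes shows that the truncation changes the logarithm by at most $CMe^{-M}q$. So the denominators are at least $e^{-o(q)}$.

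For every real $x$, interpolation, (7) and (8) now give
$$1\le\|U\|_0\le e^{o(q)}\max_{0\le j<q}|U(x+j\alpha)|\le e^{o(q)}\big(|U(x)|+e^{-cq}\big).$$
This proves the lower bound on $|U|$. The upper bound is immediate.

For (10), take $E=E_*$ and put $e_1=e^{-cq}+|z-E_*|$. Conjugate $A_z$ by the matrix with columns $U$ and $(-\overline{U_2},\overline{U_1})/|U|^2$. The result is
$$\begin{pmatrix}\xi&b(x)\\0&\bar\xi\end{pmatrix}+O(e^{o(q)}e_1),\qquad |b|\le e^{o(q)}.$$
Apply a constant diagonal conjugacy that multiplies the upper right entry by $e_1^{1/2}$. The resulting cocycle has norm at most $1+e^{o(q)}e_1^{1/2}$. ∎

### 4.3. Nonresonant energies

Fix $\delta>0$ sufficiently small in terms of $c$, $h$ and $N_0$. Put $\tau=e^{-16\delta q}$. Let $\mathcal G_q\subset\mathcal D$ be the set of $E$ with $|E-E_*|\le1/q$ such that
$$\|2\rho(E)-k\alpha\|\ge e^{-\delta q}\quad\text{for }|k|\le9q, \tag{11}$$
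$$\rho(E)\in DC(e^{-20\delta q}). \tag{12}$$

**Lemma 8.** *Let $q$ be large and $E\in\mathcal G_q$. Then $A_E$ is conjugate to a cocycle of rotations, and there is $\sigma_E\le-c_1/5$ such that*
$$|\rho(E+t)-\rho(E)-\sigma_Et|\le Ce^{-\delta q}|t|\qquad(-\tau\le t\le\tau). \tag{13}$$
*For every $x$ there is a hyperbolic disc of radius $Ce^{-\delta q}$ in $\{|w|<1\}$ that contains both $\mathcal E^u_{E+i\eta}(x)$ and $\overline{\mathcal E^s_{E+i\eta}(x)}$ for all sufficiently small $\eta>0$.*

*Proof. Step 1: a determinant bound.* Let $M$ be the real trigonometric polynomial with columns $\operatorname{Re}U$ and $\operatorname{Im}U$. By (8), there is a constant rotation $R$ such that
$$AM=M(\cdot+\alpha)R+\Xi,\qquad\|\Xi\|_0\le Ce^{-cq}. \tag{14}$$
The functions $M$, $\det M=\operatorname{Im}(\overline{U_1}U_2)$ and $MM^T=\operatorname{Re}(U\overline U^T)$ have all their frequencies in $(-q,q)$.

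Take determinants in (14), and use $\|j\alpha\|\ge1/(2q)$ for $0<|j|<q$. It follows that every nonconstant Fourier coefficient of $\det M$ is $O(q^2e^{-cq})$. We claim that the mean $d_0$ of $\det M$ satisfies
$$|d_0|\ge e^{-2\delta q}. \tag{15}$$

Suppose not. The larger eigenvalue of $N=MM^T$ is at least $e^{-o(q)}$, and the smaller is at most $e_2:=e^{-4\delta q+o(q)}$. Thus $N=VV^T+O(e_2)$, where $V$ is a continuous eigenvector defined up to sign, and $e^{-o(q)}\le|V|\le q$. By (14), $ANA^T=N(\cdot+\alpha)+O(qe^{-cq})$. Hence
$$AV=\pm V(\cdot+\alpha)+O(e^{o(q)}e_2).$$

Conjugate $A$ by the $PSL(2,\mathbb R)$-valued map with columns $V$ and $R_{1/4}V/|V|^2$, and rescale diagonally as in Lemma 7. The result is within $e^{-2\delta q+o(q)}$ of $\pm\mathrm{Id}$. The degree $k$ of this conjugacy is the winding number of the nonvanishing trigonometric polynomial $N_{11}-N_{22}+2iN_{12}$. So $|k|<q$. By (F2), $\|2\rho(E)-k\alpha\|\le e^{-2\delta q+o(q)}$, contradicting (11). This proves (15).

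*Step 2: conjugacy to rotations.* Changing the sign of a column of $M$ if necessary, assume $d_0>0$. Put $s=\delta/(2\pi)$. Then
$$\|M\|_s\le e^{\delta q+o(q)},\qquad \|\det M-d_0\|_s\le e^{-(c-\delta)q+o(q)}.$$
Since $\|\Xi\|_h\le Cqe^{2\pi hq}$, the three-lines theorem gives $\|\Xi\|_s\le e^{-3cq/4}$ for small $\delta$. Therefore $B=M/\sqrt{\det M}$ satisfies
$$\|B\|_s\le e^{2\delta q+o(q)},\qquad\|\tilde A-R\|_s\le\epsilon:=e^{-cq/2},\qquad\text{where }\tilde A=B(\cdot+\alpha)^{-1}AB .$$

The first column of $M$ winds fewer than $q$ times. So the degree of $B$, in the sense of (F2), has modulus less than $2q$. Write $R=R_{\varphi_0}$. By (F2), (11) and (12),
$$\rho(\tilde A)\in DC\big(e^{-20\delta q}/(4q^2)\big),\qquad \|2\varphi_0-j\alpha\|\ge\tfrac12e^{-\delta q}\quad(|j|\le7q). \tag{16}$$
We may assume $21N_0\delta<c/2$, so (F3) applies. It gives $B'=\mathrm{Id}+O(\epsilon^{1/2})$ conjugating $\tilde A$ to $R_{\varphi(x)}=R+O(\epsilon^{1/2})$.

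*Step 3: varying the energy.* Let $X=B^{-1}A_E^{-1}(\partial_EA_E)B$. It is real and traceless, and $\|X\|_s\le e^{5\delta q}$. Write $X=2\pi\sigma(x)R_{1/4}+X'$, with $X'$ symmetric and traceless.

Conjugation by $R$ rotates the plane of symmetric traceless matrices through twice the angle of $R$. By (16), we can therefore solve $R^{-1}Z(\cdot+\alpha)R-Z=X'$ in the Fourier modes $|j|\le7q$. The remaining modes of $X'$ sum to $O(e^{-2\delta q})$. This gives a real traceless $Z$ with $\|Z\|_0\le Ce^{6\delta q}$ and
$$X+Z-R^{-1}Z(\cdot+\alpha)R=2\pi\sigma R_{1/4}+O(e^{-\delta q}).$$

Put $B_t=BB'e^{tZ}$. For complex $t$ with $|t|\le\tau$ and real $x$, Taylor expansion gives
$$B_t(x+\alpha)^{-1}A_{E+t}(x)B_t(x)=R_{\varphi(x)+t\sigma(x)}+O(|t|e^{-\delta q}). \tag{17}$$
Indeed, the identity is exact at $t=0$. The additional errors are $O(|t|\epsilon^{1/2}e^{6\delta q}+|t|^2e^{12\delta q})$.

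For real $t$, (F2) and continuity of $\rho$ give (13) with $\sigma_E=\int\sigma$. By Lemma 5 and (6), $c_1\le4(-\sigma_E+Ce^{-\delta q})$. Hence $\sigma_E\le-c_1/5$.

*Step 4: the invariant lines.* Choose a real trigonometric polynomial $\psi$ with
$$\|\sigma+\psi-\psi(\cdot+\alpha)-\sigma_E\|_0\le e^{-\delta q}.$$
Take $t=i\eta$ with $\eta>0$ sufficiently small, and conjugate (17) by $R_{t\psi}$. The result is $R_{\varphi+i\eta\sigma_E}+O(\eta e^{-\delta q})$. Its action $w\mapsto w'$ on $|w|\le1$ satisfies
$$|w'|\le e^{4\pi\eta\sigma_E}|w|+C\eta e^{-\delta q}.$$

For a suitable constant $C'$, the disc $|w|\le C'e^{-\delta q}$ is thus forward invariant. So it contains the unstable line. In the same way, the disc $|1/w|\le C'e^{-\delta q}$ contains the stable line. Complex conjugation of lines exchanges these two discs.

As $\eta\downarrow0$, the total conjugacy tends to the real matrix $BB'$, which acts as a hyperbolic isometry. This proves the last assertion. ∎

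*Proof of Proposition 4(a).* Given $E\in\mathcal D$, take $E_*=E$. Then $E\in\mathcal G_q$ for all large $q$. Apply Lemma 8 and let $q\to\infty$. The lines $\mathcal E^u_{E+i\eta}(x)$ and $\overline{\mathcal E^s_{E+i\eta}(x)}$ then have a common limit in $\{|w|<1\}$. ∎

### 4.4. Proof of Proposition 4(b)

*Step 1: choosing a scale.* Put $m_j=m_{E_*}(4^{-j})$ and $n=\lfloor\delta q/100\rfloor$. For large $q$, (6) and (10) give
$$5^{-j}\le m_j\le(1.9)^{-j}\qquad(n\le j\le10n).$$

Some $j_0\in(n,2n]$ satisfies $m_{j_0-1}\le25m_{j_0}$, since otherwise $m_{2n}<25^{-n}$. Let $j\ge j_0$ be the first index with $m_j\ge1.1\,m_{j+1}$. Such an index exists below $10n$, since otherwise
$$m_{10n}\ge(1.1)^{-10n}25^{-n}>(1.9)^{-10n}.$$
By the choice of $j$, we also have $m_{j-1}\le25m_j$.

Put $r=4^{-j}$ and $I_r=[E_*-r,E_*+r]$. Then $e^{-\delta q/5}\le r\le1/q$. By (6),
$$m_j-m_{j+1}\le\nu(I_r)\log4\le m_{j-1}.$$
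Therefore
$$\frac{c_1r}{100}\le\frac{m_{j-1}}{400}\le\nu(I_r)\le(1.9)^{-n}. \tag{18}$$

*Step 2: a long nonresonant interval.* The interval $2\rho(I_r)$ has length $\nu(I_r)=o(1/q)$. Among any $q$ consecutive integers $k$, at most one can therefore violate (11) somewhere on $I_r$. By monotonicity of $\rho$, condition (11) fails on at most $19$ subintervals of $I_r$, each of $\nu$-measure at most $2e^{-\delta q}$.

By (18), their total measure is $o(\nu(I_r))$. Hence one of the at most $20$ remaining intervals, say $I'$, has
$$\nu(I')\ge10^{-4}m_{j-1}.$$

Since $L\ge0$ is subharmonic, the Poisson bound gives $L\le7m_{j-1}$ on $|z-E_*|\le3r$. Jensen's formula on a circle of radius $2r$ centered in $I'$ then gives
$$\nu(I')\log(2r/|I'|)\le7m_{j-1}.$$
Thus $|I'|\ge4c_*r$ for an absolute constant $c_*>0$.

*Step 3: $\mathcal G_q$ almost fills $I'$.* On $I'$ only (12) can fail. Summing the lengths of the excluded intervals of values of $2\rho$ gives
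$$\nu(I'\setminus\mathcal G_q)\le5e^{-20\delta q}=o(\tau). \tag{19}$$
In particular, $I'$ meets $\mathcal G_q$.

Let $I''\subset I'$ be an interval of length $\tau$ with an endpoint $E\in\mathcal G_q$. By (13),
$$\nu(I'')=(2+o(1))|\sigma_E|\tau.$$
For $E'\in I''\cap\mathcal G_q$, apply (13) at both $E$ and $E'$. This gives $|\sigma_{E'}-\sigma_E|\le2Ce^{-\delta q}$. So the restriction of $\rho$ to $I''\cap\mathcal G_q$ has Lipschitz constant at most $(1+o(1))|\sigma_E|$. It follows that
$$\nu(I''\cap\mathcal G_q)\le(2+o(1))|\sigma_E|\,|I''\cap\mathcal G_q| .$$
Together with (19) and $|\sigma_E|\ge c_1/5$, these estimates give $|I''\setminus\mathcal G_q|=o(\tau)$, uniformly in $I''$.

In particular, the half of $I''$ farther from $E$ contains another point of $\mathcal G_q$. Start from one point of $I'\cap\mathcal G_q$ and repeat this in both directions. We cover $I'$, apart from a set of length at most $2\tau$, by at most $2|I'|/\tau+2$ such intervals.

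Since $\tau=o(r)$, we get $|I'\setminus\mathcal G_q|=o(|I'|)$. Thus $|\mathcal D\cap I_r|\ge2c_*r$ for large $q$. Finally, $r\to0$ as $q\to\infty$. ∎

## 5. Proofs of the theorems

**Proposition 9.** *In the setting of Section 3, suppose $A_E$ is regular for every real $E\in\Omega$. Then, for every $\theta$, the spectrum of $H_\theta$ in $\Omega$ equals $\Sigma$ and is purely absolutely continuous. It has upper density at least $c_*$ at each of its points.*

*Proof.* By (F1), Proposition 4 applies.

If $A_E$ is UH, then $P_z$ extends holomorphically across $E$. By (5), so does every diagonal Green's function. Hence $\sigma(H_\theta)\cap\Omega\subset\Sigma$.

If $E\in\mathcal D$, no nonzero solution of $J_Eu=0$ decays at either end, because $A_E$ is conjugate to rotations and $|\omega_E|=1$. The construction at the start of Lemma 2 then shows that $(J_E)_\theta$ is not invertible. Thus $\mathcal D\subset\sigma(H_\theta)$. Proposition 4(b) now gives both $\sigma(H_\theta)\cap\Omega=\Sigma$ and the density bound.

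Let $\mu$ be the spectral measure of $\delta_j$, and let $F$ be its Borel transform. For $E\in\mathcal D$, Proposition 4(a) says that conjugation exchanges the two eigenlines of $P_{E+i0}$. Hence $P_{E-i0}=-P_{E+i0}$, and (5) gives
$$\operatorname{Re}F(E+i0)=f(E),\qquad E\in\mathcal D .$$
Replacing $f(z)$ by $\frac12(f(z)+\overline{f(\bar z)})$, we may assume that $f$ is real on $\mathbb R$.

We now localize (F4). The singular part $\mu_s$ is carried by points $E_1$ with $\int(t-E_1)^{-2}d\mu(t)=\infty$. At such a point, Fatou's lemma gives $\operatorname{Im}F(z)/\operatorname{Im}z\to\infty$ as $z\to E_1$. If $E_1\in\Omega$, we also have $\operatorname{Im}f(z)=O(\operatorname{Im}z)$. So $F-f$ has positive imaginary part on an upper half-disc centered at $E_1$.

Let $\phi$ map the upper half-plane conformally onto this half-disc, taking $(-1,1)$ onto the diameter. It extends analytically across $(-1,1)$ with $\phi'>0$. The function $(F-f)\circ\phi$ is Herglotz, and its boundary values have zero real part almost everywhere on $\phi^{-1}(\mathcal D)$. Its measure on $(-1,1)$ is the pullback of $\mu$ divided by $\phi'$, because
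$$\frac1{\phi(t)-\phi(z)}-\frac1{\phi'(t)(t-z)}$$
is real analytic for $t,z\in(-1,1)$.

By (F4), on the diameter $\mu_s$ is carried by points where $\mathcal D$ has density zero. There are no such points in $\Sigma$, so $\mu_s$ vanishes on the diameter. Countably many of these diameters carry $\mu_s|_\Omega$. Hence $\mu_s(\Omega)=0$. Since $j$ is arbitrary, the proposition follows. ∎

### Proof of Theorem B

Let $E_0\in I\cap\sigma(H_v)$. After decreasing $h$, subcriticality gives (1) with $\kappa_0=\kappa/2$. By (F1), all $A_E$ with $E\in\Omega\cap\mathbb R$ are regular if $\varepsilon$ is small. So Proposition 9 applies.

Finitely many such discs cover $I\cap\sigma(H_v)$. The rest of $I$ has positive distance from $\sigma(H_v)$, so it stays in the resolvent set when $W$ is small. ∎

### Proof of Theorem A for $|\lambda|<1$

Put $\varrho=6/(1-|\lambda|)=e^{2\pi h}=e^\kappa$. For $E_0\in\sigma(H_v)$ we have $|E_0|\le2+2|\lambda|$. Hence
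$$\|A_\circ\|_h\le3+2|\lambda|+|\lambda|(\varrho+\varrho^{-1})\le\varrho-\tfrac12 .$$
Thus (1) holds with $C_0=1$ and $\kappa_0=\log(\varrho-\frac12)$, for every $\alpha$.

Choose $\varepsilon=\varepsilon(\lambda)$ so small that Section 3 applies and $\|A_z\|_h\le\varrho-\frac14$. For real $E\in\Omega$ and $y<h$ close to $h$, we then have
$$L(A_E(\cdot+iy))<2\pi y.$$
The left side is a nonnegative, even, convex function of $y$ with slopes in $2\pi\mathbb Z$. Its right slope at $0$ must therefore vanish, so $A_E$ is regular.

Since $\|W_\theta\|<\varepsilon$, the discs $\Omega$ centered at points of $\sigma(H_v)$ cover $\sigma(H_\theta)$. Apply Proposition 9. ∎

### Proof of Theorem A for $|\lambda|>1$

Take $h$ large, and then take $\kappa>\log(3+3|\lambda|+|\lambda|e^{2\pi h})$. Then (1) holds with $C_0=1$, uniformly in $\alpha$ and $E_0\in\sigma(H_v)$. Choose $\varepsilon$ so that Section 3 applies and $\|A_z-A_\circ\|_h\le1$.

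On the line $\operatorname{Im}x=y\in(0,h)$, the upper left entry of $A_z$ has modulus $|\lambda|e^{2\pi y}+O_\lambda(1)$. The other entries have modulus at most $2$. For large $y$ the cone $|Y_2|\le|Y_1|$ is invariant, and
$$L(A_z(\cdot+iy))=\log|\lambda|+2\pi y+O_\lambda(e^{-2\pi y}).$$
If $h=h(\lambda)$ is large enough, convexity at $y=0,h/3,2h/3$ gives
$$L(z)\ge\tfrac12\log|\lambda|\qquad(z\in\Omega).$$

Fix $\theta$, and let $w^u,w^s$ be the coordinates of $\mathcal E_z^u(\theta),\mathcal E_z^s(\theta)$. By (4), the functions $w^u$ and $1/w^s$ are bounded and holomorphic on the upper half of $\Omega$. They have boundary values of modulus at most $1$ at almost every real $E\in\Omega$. Consider
$$p_n(z)=\frac1n\log\left|\frac{\ell(A_z^{(-n)}(\theta)Y)}{\ell(Y)}\right|,\qquad 0\ne Y\in\mathcal E^u_z(\theta).$$
These functions are harmonic, are uniformly bounded by (4), and converge to $-L(z)$. By the Poisson representation, every weak-$*$ limit of their boundary values is at most $-\frac12\log|\lambda|$ almost everywhere.

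If $|w^u(E+i0)|<1$, then $[Y]>0$ on the limiting line. This quantity is conserved by the real cocycle $A_E$, and $|\ell(Y)|^2\ge2[Y]$. Hence $\liminf_n p_n(E+i0)\ge0$. By Fatou's lemma, such $E$ form a null set.

So the limiting unstable line is real for almost every $E$. The same holds for the stable line, using forward iterates and $Y_1-iY_2$ in place of $\ell$. The two limits are distinct almost everywhere, because $1-w^u/w^s$ is bounded, holomorphic and not identically zero.

Thus $P_{E+i0}=P_{E-i0}$ almost everywhere. By (5), $\operatorname{Im}F(E+i0)=0$ almost everywhere on $\Omega\cap\mathbb R$, for every $j$. The discs $\Omega$ cover the spectrum, so $H_\theta$ has no absolutely continuous part. ∎
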